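\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hh}{\mathbb H}
\newcommand{\M}{{\bf M}}
\newcommand{\A}{\mathcal A}
\newcommand{\OF}{\mathcal O_F}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ip}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\dist}{dist}

\title[Instability of the spectral gap]{Instability of the spectral gap for geodesic and frame flows on hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the essential spectral gap of a hyperbolic geodesic flow can drop by a definite amount under arbitrarily small smooth volume-preserving perturbations. On closed arithmetic $n$-manifolds of standard type it drops from $(n-1)/2$ to at most $1/2+\eps$, and on suitable closed surfaces from $1/2$ to at most $1/4+\eps$. In particular, the gap of size $1$ for the frame flow in dimension $3$ is not stable.
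\end{abstract}

\maketitle

\section{Introduction}

The correlations of a smooth Anosov flow with generator $Y$ are governed by its Pollicott--Ruelle resonances, the poles of the meromorphic continuation of $(Y+\la)^{-1}$ \cite{BL07,FS11}. The \emph{essential spectral gap}
\[
\gap(Y):=\sup\{\beta\,|\, Y\text{ has finitely many resonances in }\Re\la>-\beta\}
\]
limits the precision of any expansion of correlations with finitely many terms. For the geodesic vector field $X$ on the unit tangent bundle $S\M$ of a closed hyperbolic $n$-manifold, one has $\gap(X)=(n-1)/2$ \cite{DFG15}. For $n=3$, Guillarmou and K\"uster \cite{GK21} gave a semiclassical proof that the resolvent of the frame flow also has only finitely many poles in $\Re\la>-1$. They hoped that their method would reach beyond the homogeneous setting.

The existence of \emph{some} gap is now known in many non-homogeneous cases. These include contact Anosov flows \cite{Li04}, mixing Anosov flows in dimension three \cite{TZ23}, ergodic frame flows in variable negative curvature \cite{Wu26}, and all smooth time changes of hyperbolic frame and geodesic flows \cite{DQ26}. These results do not give the size of the gap, and the first question about its size is whether it survives small perturbations. There are two reasons to expect that it does. Each resonance moves continuously with the flow \cite{BL07,GB18}. Moreover, a \emph{contact} flow close to $X$ has a gap of at least $(n-1)/2-o(1)$ \cite{Ts12,NZ15}, and its high frequency resonances lie in narrow bands \cite{FT13}.

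The goal of this paper is to show that the answer is negative. For a smooth function $\rho>0$ on $S\M$, put $X_\rho:=\rho^{-1}X$. This time change is Anosov and preserves a smooth volume. We say that $\M=\Gamma\backslash\Hh^n$ is arithmetic \emph{of standard type} if $\Gamma$ consists of integral automorphisms of an admissible quadratic form, as in condition (A) of Section~\ref{sec:pieces}. The forms $x_1^2+x_2^2+x_3^2-7x_0^2$ and $x_1^2+\dots+x_n^2-\sqrt2\,x_0^2$ give closed examples.

Our main results are the following two special cases of Theorem~\ref{th:main} in Section~\ref{sec:sums}.

\begin{theo}\label{th:1}
Let $\M$ be a closed oriented arithmetic hyperbolic manifold of standard type and of dimension $n\geq3$, and let $\beta>1/2$. Every neighborhood of $1$ in $C^\infty(S\M)$ contains a function $\rho$ such that $X_\rho$ has infinitely many resonances in $\Re\la>-\beta$. In particular,
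\[
\liminf_{\rho\to1}\gap(X_\rho)\leq\frac12<\frac{n-1}{2}=\gap(X).
\]
\end{theo}

\begin{theo}\label{th:2}
For every $\beta>1/4$ there is a closed oriented hyperbolic surface $\M$ such that every neighborhood of $1$ in $C^\infty(S\M)$ contains a function $\rho$ for which $X_\rho$ has infinitely many resonances in $\Re\la>-\beta$.
\end{theo}

Thus the essential spectral gap is not lower semicontinuous among smooth volume-preserving Anosov flows, even at geodesic flows of constant curvature, and the band structure does not persist outside the contact class. We show in Section~\ref{sec:frame} that the theorem of \cite{GK21} fails for arbitrarily small time changes of the frame flow. The same perturbations rule out an error $O(e^{(n-1-\beta)T})$ in the prime orbit theorem. For $\beta<(n-1)/2$, this is much larger than the square root of the main term.

The proof uses closed geodesics made of $L$ long blocks, separated by passages along a fixed closed geodesic. The length of such a geodesic is a sum of block lengths $t_i$ and of one interaction term per passage. By arithmeticity, $e^{t_i}$ is close to an algebraic integer. The main part of the interaction is a cross-ratio which is constant along the passage. It can therefore be cancelled \emph{exactly} by a time change whose size is inverse to the length of the passage. After this, the trace formula contains products of sums resembling $\sum m^{i\tau}$. Near $m=\tau/2\pi$, about $\sqrt\tau$ consecutive terms of such a sum have the same phase. We isolate these terms by averaging over finitely many further parameters of the time change.

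Several ingredients have precedents. Arithmetic coincidences among lengths were turned into spectral lower bounds through trace formulas by Anantharaman \cite{An10} and Jakobson--Naud \cite{JN10}, following Selberg and Hejhal. Naud \cite{Na19} averaged traces over families of cocycles. The integrality which we use is related to the large eigenfunctions of Rudnick--Sarnak \cite{RS94} and Donnelly \cite{Do07}. The quadratic term which we insert along a closed orbit is the one measured by the cocycle of Foulon--Hasselblatt \cite{FH03}. A failure of semicontinuity in a different regime, for the double exponential mixing of analytic observables, was found by Shchetka \cite{Sh26}.

We conclude with the limits of the result. Our perturbations are time changes, and we do not decide whether the gap of a frame flow can jump under perturbations of the metric. We only bound the $\liminf$ from above, and we make no claim about typical perturbations or about hyperbolic manifolds without arithmetic structure.

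\section{Setup and notation}

\subsection{Algebraic description of the geodesic flow}\label{sec:alg}
Let $E$ be a real vector space with a bilinear form $\ip{\cdot,\cdot}$ of signature $(n,1)$, and let $\Hh^n$ be one sheet of $\{\ip{\xi,\xi}=-1\}$. We identify $S\Hh^n$ with the set of pairs $v=(\xi^+,\xi^-)$ of future null vectors with $\ip{\xi^+,\xi^-}=-1$, the base point being $(\xi^++\xi^-)/\sqrt2$. The geodesic flow is
\[
\varphi_t(\xi^+,\xi^-)=(e^t\xi^+,e^{-t}\xi^-).
\]
The strong stable and unstable manifolds are the level sets of $\xi^+$ and $\xi^-$. A vector $A\in E$ decomposes at $v$ as
\begin{equation}\label{eq:dec}
A=a_+(v)\xi^++a_-(v)\xi^-+A^\perp(v),\qquad a_\pm(v)=-\ip{A,\xi^\mp},
\end{equation}
where $A^\perp(v)$ belongs to the Euclidean space $\{\xi^+,\xi^-\}^\perp$.

Fix $v_0=(e_+,e_-)$. For $x,y\in\{e_+,e_-\}^\perp$ define the null vectors
\[
\xi^+(x):=e_++x+\tfrac12|x|^2e_-,\qquad \xi^-(y):=e_-+y+\tfrac12|y|^2e_+ .
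\]
If $v=(\xi^+,\xi^-)$ is near $v_0$, then $\xi^+$ and $\xi^-$ are positive multiples of $\xi^+(x)$ and $\xi^-(y)$ for unique $x,y$, which we call the coordinates of $v$ at $v_0$. One has
\begin{equation}\label{eq:N}
-\ip{\xi^+(x),\xi^-(y)}=e^{N(x,y)},\qquad N(x,y):=\log\big(1-x\cdot y+\tfrac14|x|^2|y|^2\big).
\end{equation}
Suppose that an isometry $g$ satisfies $gv_0=\varphi_Tv_0$, and let $O$ be its restriction to $\{e_+,e_-\}^\perp$. Then $g^{-1}$ acts on the coordinates by
\begin{equation}\label{eq:lin}
(x,y)\mapsto(e^{T}O^{-1}x,\;e^{-T}O^{-1}y).
\end{equation}
This map preserves $N$.

\subsection{Arithmetic pieces}\label{sec:pieces}
Let $\M=\Gamma\backslash\Hh^n$ be closed and oriented, with $n\geq2$. Let $\M_0$ be either $\M$ itself or a compact connected embedded $n$-dimensional submanifold with totally geodesic boundary. Let $\Gamma_0\subset\Gamma$ be the stabilizer of a component $\widetilde\M_0$ of its preimage in $\Hh^n$, and let $\delta>0$ be the critical exponent of $\Gamma_0$. The vectors whose geodesic stays in $\M_0$ form a basic set $\Lambda_0\subset S\M$ of topological entropy $\delta$ \cite{Su84}. If $\M_0=\M$, then $\delta=n-1$.

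Throughout, we assume one of the following conditions, and we define $\sigma$ accordingly.
\begin{itemize}
\item[(A)] There are a totally real number field $F\subset\R$, with ring of integers $\OF$, and a basis of $E$ in which the form and all elements of $\Gamma_0$ have entries in $\OF$. The conjugate of the form under every embedding $\iota\neq\mathrm{id}$ of $F$ is positive definite. We put $\sigma:=1$.
\item[(B)] One has $n=2$ and $\Gamma_0\subset\mathrm{PSL}_2(\Z)$. We put $\sigma:=1/2$.
\end{itemize}
We set
\begin{equation}\label{eq:beta0}
\beta_0:=n-1-\delta+\sigma/2 .
\end{equation}

\subsection{Closed orbits and the trace formula}
The letter $\gamma$ denotes a closed orbit of $X$, possibly traversed several times. We write $|\gamma|$ for its length, $\mu_\gamma$ for the number of traversals, and $P_\gamma$ for its linearized Poincar\'e map. Then $|\det(I-P_\gamma)|$ is comparable to $e^{(n-1)|\gamma|}$. The flow of $X_\rho$ has the same closed orbits and the same Poincar\'e maps, with periods $T_\rho(\gamma)=\int_\gamma\rho\,dt$. Its resonances lie in $\Re\la\leq0$.

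We use the local trace formula of Jin--Zworski \cite[Theorem 1]{JZ17}; see also \cite{JT22}, which completes one step of its proof. For every $\beta>0$ one has, in the sense of distributions on $t>0$,
\begin{equation}\label{eq:trace}
\sum_\gamma\frac{T_\rho(\gamma)\,\delta(t-T_\rho(\gamma))}{\mu_\gamma|\det(I-P_\gamma)|}=\sum_{\Re\la>-\beta}e^{\la t}+\mathcal F(t).
\end{equation}
Here $\delta(\cdot)$ is the Dirac mass, the sum on the right runs over the resonances of $X_\rho$, and $\mathcal F$ is a tempered distribution supported in $[0,\infty)$. The Fourier transform $\widehat{\mathcal F}(\zeta)$ extends holomorphically to $\Im\zeta<\beta$, and it is $O((1+|\zeta|)^d)$ in $\Im\zeta\leq\beta'$ for each $\beta'<\beta$. The exponent $d\geq1$ depends only on $n$.

\section{Construction of the time changes}\label{sec:constr}

In this section we fix $0<\eps<\min(\delta,1/4)$, an integer $L\geq2$, and a neighborhood $\mathcal U$ of $1$ in $C^\infty(S\M)$. We put $\eta_0:=1/(10L)$.

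\subsection{A horseshoe with large entropy}
The following lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:horse}
There are an open hypersurface $\Sigma\subset S\M$ transverse to $X$, of arbitrarily small diameter, a compact set $K\subset\Sigma\cap\Lambda_0$, and a finite alphabet $\A=\{p\}\sqcup\A_1\sqcup\dots\sqcup\A_L$ with the following properties.
\begin{enumerate}
\item The union $\Lambda$ of the orbits through $K$ is compact and locally maximal, and $\Lambda\cap\Sigma=K$. There is an identification $K=\A^{\Z}$ under which the first return map $\Phi$ is the shift and the return time $r$ is H\"older.
\item One can identify $\Sigma$ with a lift to $S\Hh^n$ so that
\[
\varphi_{r(\omega)}\omega=g_{\omega_0}\Phi(\omega)\quad\text{for all }\omega\in K,
\]
for some elements $g_q\in\Gamma_0$, $q\in\A$.
\item The flow on the set $\Lambda_i$ of orbits coded by $\A_i^{\Z}$ has entropy $h_i>\delta-\eps$.
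\end{enumerate}
\end{lemma}

Call a function on $K$ \emph{smooth} if it is the restriction of an element of $C_c^\infty(\Sigma)$. Functions of finitely many letters are smooth. So is $r$, since by transversality it extends smoothly near each point of $K$. Spreading $b\in C_c^\infty(\Sigma)$ over a short flow box, with a fixed bump function of integral one, gives $\tilde b\in C^\infty(S\M)$. It depends continuously on $b$ and satisfies
\begin{equation}\label{eq:spread}
\int_\gamma\tilde b\,dt=\sum_{\omega\in\gamma\cap K}b(\omega)\qquad\text{for all closed orbits }\gamma\subset\Lambda,
\end{equation}
where crossings are counted with multiplicity.

Let $v_0=(e_+,e_-)\in K$ be the constant sequence $p^\infty$, and put $T_p:=r(v_0)$. On $\Sigma$ we use the coordinates at $v_0$. On the cylinder $\{\omega_0=p\}$, the map $\Phi$ is then given by \eqref{eq:lin}, with $g=g_p$ and $T=T_p$.

\subsection{Choice of an integral vector}

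\begin{lemma}\label{lem:A}
There are $A\in E$ and $u,\kappa>0$ such that $a_+(v_0)a_-(v_0)\neq0$ and $|A^\perp(v_0)|\leq\kappa$, and such that for all $g\in\Gamma_0$ and all sufficiently large $t$,
\[
\big|e^t-|\ip{A,gA}|\big|\leq5\kappa^2\quad\Longrightarrow\quad\dist(ue^{\sigma t},\Z)\leq\eta_0 .
\]
\end{lemma}

\begin{proof}
Assume (A). By Minkowski's theorem there is $u\in\OF$ with $u>0$ and $\sum_{\iota\neq\mathrm{id}}|u^\iota|\leq\eta_0/2$. If $F=\mathbb Q$, take $u=1$. Suppose that $m\in\OF$ satisfies $|m^\iota|\leq1$ for all $\iota\neq\mathrm{id}$. Then $um$ is within $\eta_0/2$ of the integer $\operatorname{Tr}_{F/\mathbb Q}(um)$.

Let $\mathcal L$ be the set of nonzero vectors in $\OF^{n+1}$ all of whose conjugates by $\iota\neq\mathrm{id}$ have norm at most $1$. This set is invariant under $\Gamma_0$, and it meets every bounded subset of $E$ in a finite set. Choose $\kappa>0$ so small that $5u\kappa^2\leq\eta_0/2$ and that no $A\in\mathcal L$ has $|a_+(v_0)|,|a_-(v_0)|,|A^\perp(v_0)|\leq\kappa$.

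Minkowski's theorem, applied with a large bound on $|a_\pm(v_0)|$, gives $A\in\mathcal L$ with $|A^\perp(v_0)|\leq\kappa$. If one of $a_\pm(v_0)$ vanished, a suitable power of $g_p$ would contract the other and leave $|A^\perp(v_0)|$ unchanged. This would contradict the choice of $\kappa$. Finally, $m=\ip{A,gA}$ belongs to $\OF$ and has $|m^\iota|\leq1$ for $\iota\neq\mathrm{id}$, by the Cauchy--Schwarz inequality. The implication follows.

Assume (B). Realize $E$ as the space of symmetric $2\times2$ matrices, with $\ip{aa^T,bb^T}=-\det(a,b)^2$ for $a,b\in\R^2$. Take $A=aa^T$ with $a=(1,0)^T$, and put $u=1$ and $\kappa=1+|A^\perp(v_0)|$. The fixed points of $g_p$ are irrational, so $\ip{A,e_\pm}\neq0$. Moreover $|\ip{A,gA}|=c^2$ for an integer $c\geq0$. The hypothesis gives $|e^{t/2}-c|\leq5\kappa^2e^{-t/2}$, which is at most $\eta_0$ for large $t$.
\end{proof}

\subsection{Chains and the cancellation of their interactions}
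Let $k$ be a large integer. A \emph{chain} is a closed orbit in $\Lambda$ coded by a periodic word
\[
(p^kw_1p^k)(p^kw_2p^k)\cdots(p^kw_Lp^k),
\]
where $w_i$ is a nonempty word in the alphabet $\A_i$. Chains are primitive, and distinct tuples $(w_i)$ give distinct chains. Let $\omega^i\in K$ be the point where the $i$-th block $p^kw_ip^k$ starts, with $\omega^{L+1}=\omega^1$. Let $s_i$ be the time needed to traverse this block.

Each $\omega^i$ lies in the middle of a run of $2k$ letters $p$. Hence $\omega^i\to v_0$ as $k\to\infty$, uniformly over all chains. For large $k$ we can therefore define
\begin{equation}\label{eq:ti}
t_i(\gamma):=s_i+\log|a_-(\omega^i)|+\log|a_+(\omega^{i+1})| .
\end{equation}

\begin{lemma}\label{lem:int}
If $k$ is large, then $\dist(ue^{\sigma t_i(\gamma)},\Z)\leq\eta_0$ for every chain $\gamma$ and every $i$.
\end{lemma}

\begin{proof}
Write $\omega^i=(\xi^+,\xi^-)$. By Lemma~\ref{lem:horse} there is $g\in\Gamma_0$ with $g\omega^{i+1}=(e^{s_i}\xi^+,e^{-s_i}\xi^-)$. Applying $g$ to \eqref{eq:dec} at $\omega^{i+1}$ gives
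\[
gA=e^{s_i}a_+(\omega^{i+1})\xi^++e^{-s_i}a_-(\omega^{i+1})\xi^-+gA^\perp(\omega^{i+1}).
\]
Pairing with \eqref{eq:dec} at $\omega^i$, we obtain
\[
-\ip{A,gA}=\pm e^{t_i}+e^{-s_i}a_+(\omega^i)a_-(\omega^{i+1})-\ip{A^\perp(\omega^i),gA^\perp(\omega^{i+1})}.
\]
The two vectors in the last term lie in the Euclidean space $\{\xi^+,\xi^-\}^\perp$, and for large $k$ they have norm at most $2\kappa$. Since $s_i\geq2k\min r$, for large $k$ the middle term has modulus at most $\kappa^2$ and $t_i$ is large. Lemma~\ref{lem:A} applies.
\end{proof}

The next lemma is the central step. Put $c_0:=\log|a_+(v_0)a_-(v_0)|$.

\begin{lemma}\label{lem:cancel}
There are functions $\rho^{(k)}$, converging to $1$ in $C^\infty(S\M)$ as $k\to\infty$, such that every chain $\gamma$ with parameter $k$ satisfies
\[
\int_\gamma\rho^{(k)}dt=\sum_{i=1}^Lt_i(\gamma)-Lc_0 .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:ti},
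\begin{equation}\label{eq:sumt}
\sum_it_i=|\gamma|+\sum_i\log|a_+(\omega^i)a_-(\omega^i)| .
\end{equation}
The functions
\[
P(x):=\log\frac{\ip{A,\xi^+(x)}}{\ip{A,e_+}},\qquad Q(y):=\log\frac{\ip{A,\xi^-(y)}}{\ip{A,e_-}}
\]
are smooth near $0$ and vanish at $0$. By \eqref{eq:dec} and \eqref{eq:N}, near $v_0$ we have
\begin{equation}\label{eq:split}
\log|a_+a_-|-c_0=P(x)+Q(y)-N(x,y).
\end{equation}
Choose $\chi_1,\chi_2,\chi_3\in C_c^\infty(\Sigma)$, independent of $k$, which restrict on $K$ to the indicator functions of
\[
\{\omega_0=p\},\qquad\{\omega_{-1}=p,\ \omega_0\neq p\},\qquad\{\omega_{-1}\neq p,\ \omega_0=p\}.
\]
For large $k$, define
\[
b_k:=-\frac1{2k}\chi_1N(x,y)+\chi_2P(e^{-kT_p}O^kx)+\chi_3Q(e^{-kT_p}O^{-k}y).
\]
Since $O$ is orthogonal, $b_k\to0$ in $C_c^\infty(\Sigma)$. Put $\rho^{(k)}:=1+\tilde b_k$.

Along a chain, $b_k$ can be nonzero only at the crossings $\Phi^j\omega^i$ with $|j|\leq k$. Let $(x,y)$ be the coordinates of $\omega^i$. By \eqref{eq:lin}, those of $\Phi^j\omega^i$ are $(e^{jT_p}O^{-j}x,e^{-jT_p}O^{-j}y)$. The first term of $b_k$ contributes $-N(x,y)/2k$ for each of the $2k$ values $-k\leq j<k$. The second contributes $P(x)$, at $j=k$ only. The third contributes $Q(y)$, at $j=-k$ only. Their sum is the right-hand side of \eqref{eq:split} at $\omega^i$. We conclude by \eqref{eq:spread} and \eqref{eq:sumt}.
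\end{proof}

From now on $k$ is fixed, so large that Lemma~\ref{lem:int} holds, that $\rho^{(k)}$ is in the interior of $\mathcal U$, and that $\rho^{(k)}>3/4$.

\subsection{A finite-dimensional family}
Consider the sequences in $\A^{\Z}$ which obey the following rules:
\begin{itemize}
\item every maximal run of the letter $p$ has length $2k$;
\item two consecutive letters different from $p$ belong to the same $\A_i$;
\item a run of $p$ preceded by a letter of $\A_i$ is followed by a letter of $\A_{i+1}$, with indices modulo $L$.
\end{itemize}
They form a subshift of finite type, so they code a compact locally maximal set $\Lambda'\subset\Lambda$. The chains are exactly the closed orbits in $\Lambda'$ with $L$ runs of $p$.

We choose real functions $V_0,\dots,V_{L+1}\in C^\infty(S\M)$ as follows.
\begin{itemize}
\item The function $V_0\geq0$ vanishes on $\Lambda'$, and $\int_\gamma V_0\geq1$ for every closed orbit not contained in $\Lambda'$. It suffices to take $V_0$ large near the complement of an isolating neighborhood of $\Lambda'$.
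\item For $\gamma\subset\Lambda'$, the integral $\int_\gamma V_{L+1}$ is the number of runs of $p$. This is possible by \eqref{eq:spread}.
\item For $1\leq i\leq L$ and every chain, $\int_\gamma V_i=t_i(\gamma)$. This is again possible by \eqref{eq:spread}. Indeed, finitely many neighboring letters determine whether a crossing belongs to the $i$-th block, and whether it is $\omega^i$ or $\omega^{i+1}$. Thus \eqref{eq:ti} is the sum along $\gamma$ of a smooth function on $K$.
\end{itemize}
For $z=(z_0,\dots,z_{L+1})$, define
\[
\rho_z:=\rho^{(k)}+\sum_jz_jV_j,\qquad T_z(\gamma):=\int_\gamma\rho_z\,dt,\qquad V(\gamma):=\Big(\int_\gamma V_j\,dt\Big)_{0\leq j\leq L+1}.
\]
Let $Z\subset\R^{L+2}$ be an open cube centered at $0$, so small that $|z|_\infty\leq\eps$, $\rho_z\in\mathcal U$ and $\rho_z\geq1/2$ for all $z\in Z$. For a chain, we have
\begin{equation}\label{eq:period}
V(\gamma)=(0,t_1,\dots,t_L,L),\qquad T_z(\gamma)=\sum_{i=1}^L(1+z_i)t_i+L(z_{L+1}-c_0).
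\end{equation}
Conversely,
\begin{equation}\label{eq:select}
\int_\gamma V_0<1\ \text{ and }\ \Big|\int_\gamma V_{L+1}-L\Big|<1\quad\Longrightarrow\quad\gamma\text{ is a chain}.
\end{equation}

We also need to know that chains are abundant. This is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:count}
Let $\eta>0$. If $\ell_1,\dots,\ell_L$ are all sufficiently large, then at least $e^{(\delta-\eps)(\ell_1+\dots+\ell_L)}$ chains satisfy $|t_i-\ell_i|\leq\eta$ for all $i$.
\end{lemma}

\section{Estimates on sums over closed orbits}\label{sec:sums}

Let $\pi_\rho(T)$ be the number of primitive closed orbits of $X_\rho$ with period at most $T$. The main result of this section is:

\begin{theo}\label{th:main}
Let $(\M,\M_0)$ satisfy {\rm(A)} or {\rm(B)}, let $\beta>\beta_0=n-1-\delta+\sigma/2$, and let $\mathcal U$ be a neighborhood of $1$ in $C^\infty(S\M)$. There is an affine family of positive functions $\rho_z\in\mathcal U$, parametrized by a finite-dimensional open cube $Z$, such that the following holds for all $z$ in a residual subset of $Z$.
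\begin{enumerate}
\item The vector field $X_{\rho_z}$ has infinitely many resonances in $\Re\la>-\beta$.
\item There are no finite families of complex numbers $c_m,\la_m$ such that
\begin{equation}\label{eq:pot}
\pi_{\rho_z}(T)=\sum_mc_m\int_1^Te^{\la_mt}\frac{dt}t+O\big(e^{(n-1-\beta)T}\big)\qquad\text{as }T\to\infty.
\end{equation}
\end{enumerate}
\end{theo}

Theorem~\ref{th:1} is case (A) with $\M_0=\M$, for which $\beta_0=1/2$.

For Theorem~\ref{th:2}, we use that $\mathrm{PSL}_2(\Z)$ has torsion-free convex cocompact subgroups $\Gamma_0$ with $\delta$ arbitrarily close to $1$. One can take finitely generated subgroups of the commutator subgroup of $\Gamma(2)$, which has exponent $1$ and no parabolic elements; see \cite[\S1]{BK10}. Let $\M_0$ be the convex core of $\Gamma_0\backslash\Hh^2$, and let $\M$ be its double. Then (B) holds and $\beta_0=5/4-\delta$, which is as close to $1/4$ as we wish.

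Fix $\phi\in C_c^\infty((-1,1))$ equal to $1$ on $[-1/2,1/2]$. For the family of Section~\ref{sec:constr} and $j\in\{0,1\}$, define
\[
S^j_z(\tau,T):=\sum_\gamma w^j_\gamma\,\phi(T_z(\gamma)-T)\,e^{i\tau T_z(\gamma)} .
\]
Here $w^1_\gamma:=(\mu_\gamma|\det(I-P_\gamma)|)^{-1}$, while $w^0_\gamma:=e^{-(n-1)T}$ if $\gamma$ is primitive and $w^0_\gamma:=0$ otherwise. The weights are nonnegative, bounded and independent of $z$. The sums are continuous in $z$.

The proof of Theorem~\ref{th:main} compares an upper bound for these sums with the following lower bound.

\begin{prop}\label{prop:key}
Let $j\in\{0,1\}$ and let $B\subset Z$ be open and nonempty. For every sufficiently large $\tau$, there are $z\in B$ and $T\in[\frac12L\log\tau,3L\log\tau]$ such that
\[
|S^j_z(\tau,T)|\geq e^{-(\beta_0+10n\eps)T}.
\]
\end{prop}

\subsection{Consequences of a spectral gap}

\begin{lemma}\label{lem:upper}
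Let $z\in Z$ and $0<\beta'<\beta$. If $X_{\rho_z}$ has finitely many resonances in $\Re\la>-\beta$, then for $j=1$ there is $C$ such that
\begin{equation}\label{eq:upper}
|S^j_z(\tau,T)|\leq C\tau^de^{-\beta'T}\qquad\text{for all }\tau\geq2,\ 2\leq T\leq3L\log\tau .
\end{equation}
If an expansion \eqref{eq:pot} holds, the same is true for $j=0$.
\end{lemma}

\begin{proof}
Put $\psi(t):=\phi(t-T)e^{i\tau t}$. In the given range of $T$, each fixed $\la\in\mathbb C$ satisfies $\int\psi(t)e^{\la t}\,dt/t=O(\tau^{-\infty})$, by integration by parts. This bound is negligible, since $e^{-\beta'T}\geq\tau^{-3L\beta'}$.

For $j=1$, test \eqref{eq:trace} against $\psi(t)/t$. The left-hand side gives $S^1_z$, and the finitely many resonances contribute $O(\tau^{-\infty})$. After a shift of contour, the remaining term is
\[
\frac1{2\pi}\int_{\Im\zeta=\beta'}\widehat{\mathcal F}(\zeta)\Big(\int\psi(t)e^{i\zeta t}\frac{dt}t\Big)d\zeta .
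\]
The inner integral is $O(e^{-\beta'T}(1+|\Re\zeta+\tau|)^{-d-2})$, which gives \eqref{eq:upper}.

For $j=0$, we have $S_z^0=e^{-(n-1)T}\int\psi\,d\pi_{\rho_z}$. The main terms of \eqref{eq:pot} contribute $O(\tau^{-\infty})$. After one integration by parts, the remainder contributes $O(\tau e^{-\beta T})$.
\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
We may assume that $B=\{|z-z^0|_\infty<10\eta\}$ with $\eta\leq1/10$. All constants below are independent of $\tau$. Put $\ell:=\sigma^{-1}\log\tau$.

\textbf{Choice of a window.} For $1\leq i\leq L$, define $\ell_i=\ell+O(1)$ by
\[
2\pi u\sigma e^{\sigma\ell_i}=\tau(1+z^0_i).
\]
Cover the cube $\prod_i[\ell_i-\eta,\ell_i+\eta]$ by $O(\tau^{L/2})$ cubes of side $\eta_0\tau^{-1/2}$ centered in it. By Lemma~\ref{lem:count}, there are $\bar t_i\in[\ell_i-\eta,\ell_i+\eta]$ such that the set $\mathcal G$ of chains with $\max_i|t_i-\bar t_i|\leq\frac12\eta_0\tau^{-1/2}$ satisfies
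\begin{equation}\label{eq:G}
\#\mathcal G\geq c\,e^{(\delta-\eps-\sigma/2)L\ell}.
\end{equation}
Define $\bar z$ by $\bar z_0=z^0_0$, $\bar z_{L+1}=z^0_{L+1}$ and
\begin{equation}\label{eq:zbar}
\tau(1+\bar z_i)=2\pi u\sigma e^{\sigma\bar t_i}\qquad(1\leq i\leq L).
\end{equation}
Then $|\bar z-z^0|_\infty\leq4\eta$. Put
\[
\bar V:=(0,\bar t_1,\dots,\bar t_L,L),\qquad T:=\sum_{i=1}^L(1+\bar z_i)\bar t_i+L(\bar z_{L+1}-c_0).
\]
For large $\tau$ we have $|T-L\ell|\leq2\eps L\ell$. In particular, $T$ lies in the required interval.

\textbf{Averaging over the parameters.} Choose a Schwartz function $\chi$ on $\R^{L+2}$ such that $\check\chi(\zeta):=\int\chi(s)e^{is\cdot\zeta}ds$ takes values in $[0,1]$, equals $1$ for $|\zeta|_\infty\leq\eta_0/2$, and vanishes for $|\zeta|_\infty\geq\eta_0$. Let $\chi_\tau(s):=\chi(s)\theta(\tau^{-1/4}s)$, where $\theta\in C_c^\infty(\R^{L+2})$ equals $1$ near $0$. Consider
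\[
I:=\int\chi_\tau(s)\,e^{-i\sqrt\tau\,s\cdot\bar V}\,S^j_{\bar z+s/\sqrt\tau}(\tau,T)\,ds .
\]
For large $\tau$, all parameters which occur here lie in $B$. Therefore
\begin{equation}\label{eq:Isup}
|I|\leq C\sup_{z\in B}|S^j_z(\tau,T)| .
\end{equation}
Only orbits with $|\gamma|\leq2(T+1)$ contribute to $I$. There are $\tau^{O(1)}$ of them, and they satisfy $|V(\gamma)|=O(\log\tau)$. The contribution of $\gamma$ is $w^j_\gamma e^{i\tau T_{\bar z}(\gamma)}$ times
\begin{equation}\label{eq:osc}
\int\chi_\tau(s)\,\phi\big(T_{\bar z}(\gamma)-T+\tau^{-1/2}s\cdot V(\gamma)\big)\,e^{i\sqrt\tau\,s\cdot(V(\gamma)-\bar V)}\,ds .
\end{equation}

If $|V(\gamma)-\bar V|_\infty\geq\eta_0$, then \eqref{eq:osc} is $O(\tau^{-\infty})$ by integration by parts. Indeed, each derivative of the amplitude is bounded in $L^1$, uniformly in $\tau$ and $\gamma$.

Otherwise $\gamma$ is a chain, by \eqref{eq:select}. Then \eqref{eq:period} gives $|T_{\bar z}(\gamma)-T|\leq2L\eta_0=1/5$. The factor $\phi$ in \eqref{eq:osc} thus equals $1$ on the support of $\chi_\tau$. Since $\|\chi_\tau-\chi\|_{L^1}=O(\tau^{-\infty})$, we obtain
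\begin{equation}\label{eq:I}
I=\sum_{\gamma\text{ chain}}w^j_\gamma\,\check\chi\big(\sqrt\tau(V(\gamma)-\bar V)\big)\,e^{i\tau T_{\bar z}(\gamma)}+O(\tau^{-\infty}).
\end{equation}

\textbf{Alignment of the phases.} A chain which contributes to \eqref{eq:I} has $|t_i-\bar t_i|\leq\eta_0\tau^{-1/2}$ for all $i$. By \eqref{eq:zbar} and the inequality $|e^x-1-x|\leq x^2$ for $|x|\leq1$,
\[
\big|\tau(1+\bar z_i)(t_i-\bar t_i)-2\pi u(e^{\sigma t_i}-e^{\sigma\bar t_i})\big|\leq\sigma\tau(1+\bar z_i)(t_i-\bar t_i)^2\leq2\eta_0^2 .
\]
By Lemma~\ref{lem:int}, $2\pi ue^{\sigma t_i}$ is within $2\pi\eta_0$ of $2\pi\Z$. We sum over $i$ and use \eqref{eq:period}. Modulo $2\pi$, the phase $\tau T_{\bar z}(\gamma)$ is then within $L(2\pi\eta_0+2\eta_0^2)<1$ of
\[
\tau T-2\pi u\sum_ie^{\sigma\bar t_i},
\]
a number which does not depend on $\gamma$. All the coefficients in \eqref{eq:I} are nonnegative, and $\cos1>1/2$. Hence
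\[
|I|\geq\frac12\sum_{\gamma\in\mathcal G}w^j_\gamma-O(\tau^{-\infty}).
\]

The chains in $\mathcal G$ are primitive and have $|\gamma|=L\ell+O(1)$, by \eqref{eq:sumt}. For both values of $j$, they thus satisfy $w^j_\gamma\geq c\,e^{-(n-1)(1+2\eps)L\ell}$. With \eqref{eq:G} and \eqref{eq:beta0}, this gives
\[
|I|\geq c\,e^{-(\beta_0+(2n-1)\eps)L\ell}\geq c\,e^{-(\beta_0+8n\eps)T}.
\]
In the last step we used $L\ell\leq(1+4\eps)T$, $\beta_0\leq n$ and $\eps<1/4$. The proposition now follows from \eqref{eq:Isup}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Choose $\beta'\in(\beta_0,\beta)$. Then choose $\eps$ small and $L$ large so that
\begin{equation}\label{eq:choice}
\beta_0+10n\eps+2d/L<\beta',
\end{equation}
and construct the family $(\rho_z)_{z\in Z}$ as in Section~\ref{sec:constr}. For $j\in\{0,1\}$ and $C\in\mathbb N$, let $Z_{j,C}$ be the set of $z\in Z$ for which \eqref{eq:upper} holds. It is closed in $Z$.

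Suppose that $Z_{j,C}$ contains a nonempty open set. Proposition~\ref{prop:key} then gives, for all large $\tau$, a number $T\geq\frac12L\log\tau$ with
\[
e^{-(\beta_0+10n\eps)T}\leq C\tau^de^{-\beta'T}\leq Ce^{(2d/L-\beta')T}.
\]
This contradicts \eqref{eq:choice} as $\tau\to\infty$. Every $Z_{j,C}$ is therefore nowhere dense. By Lemma~\ref{lem:upper}, both conclusions of the theorem hold outside the union of these sets.
\end{proof}

\subsection{Application to the frame flow}\label{sec:frame}
Let $\widetilde X$ generate the frame flow on the oriented frame bundle $F\M$. We regard $\rho\in C^\infty(S\M)$ as a function on $F\M$. The flow $\widetilde\varphi^\rho_t$ of $\rho^{-1}\widetilde X$ commutes with $\mathrm{SO}(n-1)$ and preserves a smooth probability measure $\nu_\rho$. It is exponentially mixing by \cite{DQ26}.

\begin{cor}
Let $\M$ be as in Theorem~\ref{th:1} and let $\beta>1/2$. There are functions $\rho$ arbitrarily close to $1$ in $C^\infty(S\M)$ with the following two properties.
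\begin{enumerate}
\item The resolvent $(\rho^{-1}\widetilde X+\la)^{-1}:C^\infty(F\M)\to\mathcal D'(F\M)$ has no meromorphic continuation to $\Re\la>-\beta$ with finitely many poles.
\item There is no finite set $\{\la_m\}\subset\mathbb C$ such that all $f,f'\in C^\infty(F\M)$ satisfy
\[
\int(f\circ\widetilde\varphi^\rho_{-t})f'\,d\nu_\rho=\sum_mp_m(t)e^{\la_mt}+O(e^{-\beta t})\qquad\text{as }t\to+\infty,
\]
with polynomials $p_m$ depending on $f,f'$.
\end{enumerate}
\end{cor}

\begin{proof}
Take $\rho$ from Theorem~\ref{th:1}. On $\mathrm{SO}(n-1)$-invariant functions, the resolvent is that of $X_\rho$, which proves (1). An expansion as in (2) would confine the poles in $\Re\la>-\beta$ of the Laplace transforms of all correlations to the set $\{\la_m\}$. This is impossible for the same reason.
\end{proof}

For $n=3$ and $\rho=1$, both the continuation and the expansion exist for every $\beta<1$ \cite{GK21}.

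\appendix
\section{Symbolic dynamics}\label{app}

\subsection{Construction of the horseshoe}

\begin{proof}[Proof of Lemma~\ref{lem:horse}]
We use Bowen's symbolic dynamics for the basic set $\Lambda_0$ \cite{Bo73}. It provides an irreducible subshift of finite type $\Omega$, a H\"older roof function, and a continuous finite-to-one semiconjugacy $\Pi$ from the suspension onto $\Lambda_0$. Each $1$-cylinder of $\Omega$ is mapped into the interior of a smooth disc transverse to $X$. The discs and the roof function can be taken as small as we wish. Moreover, there are closed nowhere dense sets $\Delta^s,\Delta^u\subset\Lambda_0$, respectively forward and backward invariant, such that a point whose orbit avoids both has only one preimage.

Choose a sequence in $\Omega$ whose forward and backward orbits are dense. It is not periodic, and its image lies outside $\Delta^s\cup\Delta^u$. Given $D$, a small enough cylinder $\mathcal C$ around it has image disjoint from $\Delta^s\cup\Delta^u$, and all flow return times to $\mathcal C$ exceed $D$. An orbit which visits $\Pi(\mathcal C)$ at arbitrarily large positive and negative times avoids $\Delta^s\cup\Delta^u$, so it has a unique coding.

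After passing to a higher block presentation, $\mathcal C$ is a vertex, and the first return loops at this vertex can be concatenated freely. Let $T(q)\geq D$ be the period of the loop $q$. By H\"older continuity of the roof function, the time spent along $q$ in any concatenation differs from $T(q)$ by at most a constant $C_0$, independent of $\mathcal C$.

Put $b:=\delta-\eps$ and $b':=\delta-\eps/2$. By irreducibility, the closed orbits through $\mathcal C$ have exponential growth rate $\delta>b'$. This forces $\sum_qe^{-b'(T(q)-C_0)}\geq1$, and so
\[
\sum_qe^{-bT(q)}\geq e^{\eps D/2-\delta C_0}.
\]
Each term of this sum is at most $1$. For large $D$, we can thus choose disjoint finite sets of loops $\A_1,\dots,\A_L$ with
\[
\sum_{q\in\A_i}e^{-b(T(q)+C_0)}>1,
\]
and one further loop $p$. The last inequality implies $h_i>b$, which is (3).

The concatenations of loops from $\A$ form a subshift of finite type. The map $\Pi$ is injective on its suspension, and this suspension is the full preimage of its image $\Lambda$. Since both the suspension and $\Lambda_0$ are locally maximal, so is $\Lambda$. Let $K$ be the image of the part of this subshift which lies in $\mathcal C$. It is contained in one transverse disc. Points of $\Lambda$ near $K$ have the form $\varphi_tv$ with $v\in K$ and $t$ small. Hence $K$ has a neighborhood $\Sigma$ in this disc with $\Sigma\cap\Lambda=K$. This proves (1).

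Lift $\Sigma$ so that $K$ lies over $\widetilde\M_0$. This is possible because distinct components of the preimage of $\M_0$ are a positive distance apart. Two orbit segments which follow the same loop cross the same small discs in the same order, with short transit times. They therefore determine the same deck transformation. It maps a point over $\widetilde\M_0$ to a point over $\widetilde\M_0$, so it belongs to $\Gamma_0$. This proves (2).
\end{proof}

\subsection{Counting chains}

\begin{proof}[Proof of Lemma~\ref{lem:count}]
Fix a letter $q_i\in\A_i$ for each $i$. For a word $w$, let $T(w)$ be the time needed to traverse $w$ in the periodic sequence $w^\infty$.

\textbf{Weak mixing.} We first check that the flow on $\Lambda_i$ is weakly mixing, by the usual cross-ratio argument; compare \cite{Da99}. Use the coordinates of Section~\ref{sec:alg} at $q_i^\infty=(e_+,e_-)$, and let $O$ be the corresponding orthogonal map. By Lemma~\ref{lem:horse}(2), $x$ depends only on the future letters and $y$ only on the past letters. The coordinates are injective on $\Sigma$, so they identify $\A_i^{\Z}$ with a product $K^+\times K^-$. Each factor contains $0$ and a nonzero point, and $K^+$ is stable under $x\mapsto e^{-T(q_i)}Ox$.

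Suppose that $f:\Lambda_i\to S^1$ is continuous and $f\circ\varphi_t=e^{iat}f$ with $a\neq0$. Then $f$ is constant on strong stable and unstable sets. For $(x,y)\in K^+\times K^-$ and $N=N(x,y)$, it therefore takes the same value at
\[
(\xi^+(x),e^{-N}\xi^-(y)),\quad(\xi^+(x),e_-),\quad(e_+,e_-),\quad(e_+,\xi^-(y)),\quad(e^{-N}\xi^+(x),\xi^-(y)).
\]
The last point is the image of the first under $\varphi_{-N}$, so $aN\in2\pi\Z$. Fix $x,y\neq0$. Then $N(e^{-jT(q_i)}O^jx,y)$ tends to $0$ as $j\to\infty$, and so it vanishes for large $j$. This means that
\[
O^jx\cdot y=\tfrac14e^{-jT(q_i)}|x|^2|y|^2\qquad\text{for all large }j .
\]
The left-hand side is a recurrent sequence, while the right-hand side is positive and tends to $0$. This is a contradiction.

\textbf{Words with prescribed ends.} For a weakly mixing suspension of a subshift of finite type with H\"older roof function and entropy $h$, the number of primitive closed orbits of period at most $T$ is asymptotic to $e^{hT}/hT$ \cite{PP90}. For large $\ell$, the set $\Lambda_i$ thus contains at least $c\,e^{h_i\ell}/\ell$ primitive closed orbits with period in $[\ell-\eta/2,\ell+\eta/2]$.

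Fix an integer $J$. The orbits which avoid the word $q_i^{2J}$ lie in a proper subshift. Its suspension has entropy less than $h_i$, since the measure of maximal entropy is unique and has full support. These orbits are therefore negligible. Cut each of the others in the middle of an occurrence of $q_i^{2J}$. We obtain at least $c\,e^{h_i\ell}/\ell$ words $w$ which begin and end with $q_i^J$ and satisfy $|T(w)-\ell|\leq\eta/2$.

\textbf{Comparison of lengths.} Consider the chains in which every $w_i$ begins and ends with $q_i^J$. We claim that there are constants $C_i$ such that $t_i-T(w_i)\to C_i$ as $J\to\infty$, uniformly over these chains.

The boundary terms in \eqref{eq:ti}, and the times spent along the two words $p^k$, converge to their values on the sequences
\[
\cdots q_{i-1}q_{i-1}\,p^{2k}\,q_iq_i\cdots\qquad\text{and}\qquad\cdots q_iq_i\,p^{2k}\,q_{i+1}q_{i+1}\cdots .
\]
It remains to compare, letter by letter, the return times along $w_i$ in the chain and in $w_i^\infty$. By H\"older continuity, their difference is exponentially small in the distance to the ends of $w_i$. At a fixed distance from either end, it converges as $J\to\infty$ to a limit determined by the two displayed sequences. The claim follows by dominated convergence.

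Choose $J$ so that $|t_i-T(w_i)-C_i|\leq\eta/2$ for all $i$. Then choose the words $w_i$ independently, using the previous step with $\ell=\ell_i-C_i$. Since $h_i>\delta-\eps$, this gives the required number of chains.
\end{proof}

\begin{thebibliography}{DFG15}

\bibitem[An10]{An10} N.~Anantharaman, \emph{Spectral deviations for the damped wave equation}, Geom. Funct. Anal. \textbf{20} (2010).

\bibitem[BK10]{BK10} J.~Bourgain and A.~Kontorovich, \emph{On representations of integers in thin subgroups of $\mathrm{SL}_2(\Z)$}, Geom. Funct. Anal. \textbf{20} (2010).

\bibitem[BL07]{BL07} O.~Butterley and C.~Liverani, \emph{Smooth Anosov flows: correlation spectra and stability}, J. Mod. Dyn. \textbf{1} (2007).

\bibitem[Bo73]{Bo73} R.~Bowen, \emph{Symbolic dynamics for hyperbolic flows}, Amer. J. Math. \textbf{95} (1973).

\bibitem[Da99]{Da99} F.~Dal'bo, \emph{Remarques sur le spectre des longueurs d'une surface et comptages}, Bol. Soc. Brasil. Mat. \textbf{30} (1999).

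\bibitem[DFG15]{DFG15} S.~Dyatlov, F.~Faure and C.~Guillarmou, \emph{Power spectrum of the geodesic flow on hyperbolic manifolds}, Anal. PDE \textbf{8} (2015).

\bibitem[Do07]{Do07} H.~Donnelly, \emph{Exceptional sequences of eigenfunctions for hyperbolic manifolds}, Proc. Amer. Math. Soc. \textbf{135} (2007).

\bibitem[DQ26]{DQ26} C.~Dong and Q.~Qiao, \emph{Exponential mixing for smooth time changes of partially hyperbolic homogeneous flows}, arXiv:2612.40993.

\bibitem[FH03]{FH03} P.~Foulon and B.~Hasselblatt, \emph{Zygmund strong foliations}, Israel J. Math. \textbf{138} (2003).

\bibitem[FS11]{FS11} F.~Faure and J.~Sj\"ostrand, \emph{Upper bound on the density of Ruelle resonances for Anosov flows}, Comm. Math. Phys. \textbf{308} (2011).

\bibitem[FT13]{FT13} F.~Faure and M.~Tsujii, \emph{Band structure of the Ruelle spectrum of contact Anosov flows}, C. R. Math. Acad. Sci. Paris \textbf{351} (2013).

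\bibitem[GB18]{GB18} Y.~Guedes Bonthonneau, \emph{Flow-independent anisotropic space, and perturbation of resonances}, arXiv:1806.08125.

\bibitem[GK21]{GK21} C.~Guillarmou and B.~K\"uster, \emph{Spectral theory of the frame flow on hyperbolic 3-manifolds}, with an appendix by C.~Hadfield, Ann. Henri Poincar\'e \textbf{22} (2021).

\bibitem[JN10]{JN10} D.~Jakobson and F.~Naud, \emph{On the resonances of convex co-compact subgroups of arithmetic groups}, arXiv:1011.6264.

\bibitem[JT22]{JT22} L.~Jin and Z.~Tao, \emph{Flat trace estimates for Anosov flows}, preprint (2022).

\bibitem[JZ17]{JZ17} L.~Jin and M.~Zworski, \emph{A local trace formula for Anosov flows}, with appendices by F.~Naud, Ann. Henri Poincar\'e \textbf{18} (2017).

\bibitem[Li04]{Li04} C.~Liverani, \emph{On contact Anosov flows}, Ann. of Math. \textbf{159} (2004).

\bibitem[Na19]{Na19} F.~Naud, \emph{On the rate of mixing of circle extensions of Anosov maps}, J. Spectr. Theory \textbf{9} (2019).

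\bibitem[NZ15]{NZ15} S.~Nonnenmacher and M.~Zworski, \emph{Decay of correlations for normally hyperbolic trapping}, Invent. Math. \textbf{200} (2015).

\bibitem[PP90]{PP90} W.~Parry and M.~Pollicott, \emph{Zeta functions and the periodic orbit structure of hyperbolic dynamics}, Ast\'erisque \textbf{187--188} (1990).

\bibitem[RS94]{RS94} Z.~Rudnick and P.~Sarnak, \emph{The behaviour of eigenstates of arithmetic hyperbolic manifolds}, Comm. Math. Phys. \textbf{161} (1994).

\bibitem[Sh26]{Sh26} E.~Shchetka, \emph{Mixing rates for analytic observables: toral endomorphisms and Anosov Blaschke deformations}, arXiv:2610.19019.

\bibitem[Su84]{Su84} D.~Sullivan, \emph{Entropy, Hausdorff measures old and new, and limit sets of geometrically finite Kleinian groups}, Acta Math. \textbf{153} (1984).

\bibitem[Ts12]{Ts12} M.~Tsujii, \emph{Contact Anosov flows and the Fourier--Bros--Iagolnitzer transform}, Ergodic Theory Dynam. Systems \textbf{32} (2012).

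\bibitem[TZ23]{TZ23} M.~Tsujii and Z.~Zhang, \emph{Smooth mixing Anosov flows in dimension three are exponentially mixing}, Ann. of Math. \textbf{197} (2023).

\bibitem[Wu26]{Wu26} W.~Wu, \emph{Exponential mixing of frame flows in negative curvature}, arXiv:2612.32366.

\end{thebibliography}
\end{document}
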